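\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Explicit unitary designs of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}
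\maketitle

\begin{abstract}
We construct exact unitary $t$-designs on $U(d)$ explicitly with $O_d(t^{d^2-1})$ points, the smallest possible order for every fixed $d$. By explicit we mean that each matrix is an affine function, with coefficients over $\QQ(i)$, of a root of a polynomial over $\QQ(i)$, and that these data are computed deterministically in polynomial time.

For all $d$ and $t$ we also obtain explicit designs with $O(tM\log M)$ points, where $M$ is the dimension of the space of functions to be averaged. The best existence bound uniform in $d$ and $t$ was quadratic in $M$.

The designs lie on a connected family of circles. The method applies to other compact homogeneous spaces, and gives explicit spherical $t$-designs on $S^n$ of the optimal order $t^n$.
\end{abstract}

\section{Introduction}

A design is a finite configuration on which the average of every function in a given class equals its integral. Spherical designs \cite{DGS} are the classical example. Our main subject is unitary designs, which stand in for Haar random unitaries in quantum information, for instance in randomized benchmarking \cite{Nakata}.

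Let $d\ge2$ and $t\ge1$. Write $\Hom(r,s)$ for the space of functions on $U(d)$ given by polynomials that are homogeneous of degree $r$ in the matrix entries and of degree $s$ in their conjugates.

\begin{definition}
A non-empty finite multi-set $X$ on $U(d)$ is a unitary $t$-design if
\[
\frac1{|X|}\sum_{U\in X}f(U)=\int_{U(d)}f(U)\dd U
\]
for all $f\in\Hom(t,t)$. It is a strong unitary $t$-design if this holds for all $f\in\Hom(r,s)$ with $0\le r,s\le t$.
\end{definition}

Let $l(d,t)$ be the least size of a unitary $t$-design, and put $M=\dim\Hom(t,t)$. Roy and Scott \cite{RS} proved that $l(d,t)\ge\dim\Hom(\lceil t/2\rceil,\lfloor t/2\rfloor)$. It follows that
\begin{equation}\label{eq:lower}
l(d,t)\ge c_d\,t^{d^2-1}\qquad\text{and}\qquad l(d,t)\ge\sqrt M .
\end{equation}

Small designs are known to exist by topological arguments. After the general existence theorem of Seymour and Zaslavsky \cite{SZ}, Bondarenko, Radchenko and Viazovska \cite{BRV} obtained spherical $t$-designs of size $O_n(t^n)$ on $S^n$ by Brouwer degree theory. The extensions of their theorem to manifolds \cite{EMO,GG} give $l(d,t)=O_d(t^{d^2-1})$. Uniformly in $d$ and $t$, Kane \cite{Kane} proved $l(d,t)\le M^2$ and conjectured a bound $O(M)$. If unequal weights are allowed, $M$ points suffice \cite{RS}.

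The known explicit designs are much larger. Bannai, Nakata, Okuda and Zhao \cite{BNOZ} constructed unitary designs for all $d$ and $t$ from zeroes of zonal spherical functions. Their bound on the size is $(t+1)^{2(t+1)}$ for $d=2$, and each step of their induction raises it to a power of at least $t+1$. On spheres there are the explicit designs of Xiang \cite{Xiang}, and product constructions \cite{RB,KM} whose exponent of $t$ is at least quadratic in the dimension. To our knowledge no explicit construction of optimal order was known, even on $S^2$. Du, Cheng and Ma \cite{DCM} recently found exact weighted designs with shallow circuits, which addresses a different measure of cost.

Call a number, matrix or polynomial \emph{rational} if it is defined over $\QQ(i)$. For an orthogonal projection $P$ and $|z|=1$, put $c_P(z)=I+(z-1)P\in U(d)$. We prove the following.

\begin{theorem*}
There are constants $C_d$, depending only on $d$, and an absolute constant $C$ with the following property. Suppose that the integer $N$ satisfies
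\[
\text{\textup{(1)}}\quad N\ge C_d\,t^{d^2-1}\qquad\text{or}\qquad\text{\textup{(2)}}\quad N\ge C\,tM\log M .
\]
Then there is a unitary $t$-design on $U(d)$ of size exactly $N$ of the form
\[
X=\bigsqcup_j\ \{\,c_{P_j}(z)\,U_j\ :\ p_j(z)=0\,\},
\]
where $P_j$ is a rational orthogonal projection, $U_j$ is a rational unitary matrix, and $p_j$ is a rational polynomial with all its roots on the unit circle. A deterministic algorithm lists the triples $(P_j,U_j,p_j)$ in time polynomial in $N$, with $d$ regarded as fixed in case \textup{(1)}.
\end{theorem*}

By \eqref{eq:lower}, case (1) has optimal order for every $d$. The two cases together give size $M^{1+o(1)}$ as $M\to\infty$ (Corollary~\ref{cor:uniform}). Multiplying $X$ by the $(t+1)$-th roots of unity gives a strong unitary $t$-design. As in \cite{BNOZ}, repeated points are allowed.

We first find a weighted design on a connected family of circles by linear programming. We then move weight across the intersections until each circle carries an integer mass. Finally, on each circle, we replace the weights by the roots of one polynomial given by a formula. Several ingredients come from earlier work. Kane \cite{Kane} sought designs on connected graphs in the sphere, and Ehler and Gr\"ochenig \cite{EG} used connected unions of circles for design curves. Obtaining positive weights by duality follows \cite{MNW}. Obtaining equal weights from a polynomial with no zeroes in the disc is a classical device of Chebyshev-type quadrature; see \cite{Kuij}. Replacing unit masses by their centres of mass is borrowed from the approximation of subharmonic functions \cite{LM}.

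Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:circle} treats a single circle. The general construction is in Section~\ref{sec:network}, and Section~\ref{sec:homog} applies it to homogeneous spaces. Section~\ref{sec:unitary} proves the Main Theorem, Section~\ref{sec:sphere} records the consequences for spheres, and Section~\ref{sec:discussion} describes what remains open. The Appendix contains two auxiliary algorithms.

\section{Multi-sets, circles and networks}\label{sec:prelim}

Let $\cM$ be a compact space with a probability measure $\mu$. Let $V$ be a finite-dimensional space of continuous real functions on $\cM$ that contains the constants. A non-empty finite multi-set $X$ on $\cM$ is a \emph{$V$-design} if $\sum_{x\in X}f(x)=|X|\int f\dd\mu$ for all $f\in V$. Multi-sets and roots are always counted with multiplicity.

Let $\TT$ be the unit circle, and let $\int_\TT$ denote the mean over $\TT$. Fix an integer $\tau\ge1$. A \emph{grid} is a finite set of rational points of $\TT$ that cuts it into arcs of length at most $1/(50\tau)$. The set
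\[
Z_m=\Bigl\{\pm\frac{m+ik}{m-ik}\ :\ k\in\mathbb Z,\ |k|\le m\Bigr\}
\]
has $4m$ points, contains $1$, and cuts $\TT$ into arcs of lengths between $1/m$ and $2/m$. So it is a grid if $m\ge100\tau$.

\begin{definition}
A circle is a map $\gamma:\TT\to\cM$ such that $f\circ\gamma$ is a trigonometric polynomial of degree at most $\tau$ for every $f\in V$. A network is a finite family of circles $\gamma_j$, each with a grid $Z^j$. Its nodes form the multi-set $Y=\bigsqcup_j\gamma_j(Z^j)$. The network is connected if the graph joining $i$ and $j$ whenever $\gamma_i(Z^i)$ meets $\gamma_j(Z^j)$ is connected.
\end{definition}

We use two standard facts.

\begin{fact}[Bernstein's inequality {\cite[Chapter X]{Zyg}}]\label{fact:bern}
A trigonometric polynomial $\phi$ of degree at most $\tau$ satisfies $\int_\TT|\phi'|\le\tau\int_\TT|\phi|$, the derivative being taken in the angle.
\end{fact}

\begin{fact}[Farkas' lemma and linear programming \cite{Sch}]\label{fact:farkas}
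Let $Y\subset\cM$ be finite. Let $\Lambda$ be a linear functional on $V$ with $\Lambda(f)\ge0$ whenever $f\ge0$ on $Y$. Then $\Lambda(f)=\sum_{y\in Y}u_yf(y)$ for some $u_y\ge0$. For rational data, rational $u_y$ can be found in deterministic polynomial time, with at most $\dim V$ of them non-zero.
\end{fact}

\section{Designs on the circle}\label{sec:circle}

Let $\zeta_1,\dots,\zeta_L$ be a grid in cyclic order, with $\zeta_{L+1}=\zeta_1$. Let $w_1,\dots,w_L\ge1$ be weights whose sum $s$ is an integer. Put $s_0=0$, $s_j=w_1+\dots+w_j$ and
\[
\theta_j=s_j-\lfloor s_j\rfloor,\qquad n_j=\lfloor s_j\rfloor-\lfloor s_{j-1}\rfloor-1\ge0,\qquad b_j=\theta_j\zeta_j+(1-\theta_j)\zeta_{j+1}.
\]
Define
\begin{align*}
h(z)&=\prod_{j=1}^L\frac{(1-\zeta_jz)^{\theta_j}(1-\zeta_{j+1}z)^{1-\theta_j}}{1-b_jz}=1+\sum_{k\ge1}h_kz^k,\\
H(z)&=1+\sum_{k=1}^{2\tau-1}\min(1,2-k/\tau)\,h_kz^k,\qquad Q(z)=H(z)\prod_{j=1}^L(1-b_jz),\\
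p(z)&=\bigl(z^{L+3\tau}Q(1/z)+\overline Q(z)\bigr)\prod_{j=1}^L(z-\zeta_j)^{n_j}.
\end{align*}
Here $\overline Q$ is obtained from $Q$ by conjugating the coefficients. If the weights are rational, then so is $p$.

\begin{proposition}\label{prop:circle}
The polynomial $p$ has degree $s+3\tau$, and all its roots lie on $\TT$. Every trigonometric polynomial $\phi$ of degree at most $\tau$ satisfies
\[
\sum_{p(z)=0}\phi(z)=\sum_{j=1}^Lw_j\phi(\zeta_j)+3\tau\int_\TT\phi .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:circle}]
We first show that $H$ has no zero in the closed unit disc. Put $r=1-1/(4\tau)$ and $\ell=1/(50\tau)$, and fix $|z|\le r$. Let $I_j$ be the arc from $\zeta_j$ to $\zeta_{j+1}$, of length $\ell_j\le\ell$.

If $\xi\in I_j$ and $\zeta$ lies on the chord of $I_j$, then $|\zeta-\xi|\le\ell\le(1-r)/2$, and so $|1-\zeta z|\ge|1-\xi z|/2$. The second derivative of $\zeta\mapsto\log(1-\zeta z)$ along the chord is therefore at most $4|1-\xi z|^{-2}$ in modulus. The logarithm of the $j$-th factor of $h$ is the error of linear interpolation of this function at $b_j$. Its modulus is thus at most
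\[
\frac{\ell_j^2}{8}\cdot4\min_{\xi\in I_j}|1-\xi z|^{-2}\le\frac\ell2\int_{I_j}\frac{|\mathrm d\xi|}{|1-\xi z|^2}.
\]
Summing over $j$ and using $1-r^2\ge7/(16\tau)$, we get
\[
|\log h(z)|\le\frac{\pi\ell}{1-|z|^2}\le\frac{16\pi}{350}<0.15 .
\]
Hence $|h-1|<1/6$ for $|z|\le r$.

Let $\sigma_m$ be the Fej\'er mean, which multiplies the $k$-th coefficient by $\max(0,1-k/m)$. Then $H-1=(2\sigma_{2\tau}-\sigma_\tau)(h-1)$, so $|H-1|<1/2$ on $|z|=r$. Since $\deg H<2\tau$ and $r^{2\tau}\ge1/2$, the maximum principle gives $|H-1|<1$ for $|z|\le1$.

As $|b_j|\le1$, we can now write $Q(z)=\prod_{i=1}^m(1-a_iz)$ with $|a_i|\le1$ and $m\le L+2\tau-1$. Put
\[
Q^*(z)=z^{L+3\tau}\,\overline Q(1/z)=z^{L+3\tau-m}\prod_{i=1}^m(z-\overline{a_i}).
\]
Comparing factors shows that $|Q^*|<|Q|$ for $|z|<1$ and $|Q^*|>|Q|$ for $|z|>1$. Hence
\[
Q(z)+Q^*(z)=\prod_{l=1}^{L+3\tau}(1-z_lz)\qquad\text{with all }|z_l|=1,
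\]
and the first factor of $p$ is $\prod_l(z-z_l)$.

Modulo $z^{\tau+1}$ we have $Q^*\equiv0$ and $H\equiv h$. So
\[
\prod_l(1-z_lz)\equiv\prod_j(1-\zeta_jz)^{\theta_j}(1-\zeta_{j+1}z)^{1-\theta_j}\pmod{z^{\tau+1}} .
\]
Take logarithms and use $\theta_0=\theta_L=0$ and $w_j=n_j+\theta_j+(1-\theta_{j-1})$. This gives
\[
\sum_lz_l^k=\sum_j(w_j-n_j)\zeta_j^k\qquad(1\le k\le\tau),
\]
which is the claim for $\phi=z^k$. Conjugation gives the claim for $z^{-k}$. For $\phi=1$ it follows from $\sum_jn_j=s-L$.
\end{proof}

\section{Construction of designs from networks}\label{sec:network}

The next theorem reduces the construction of a design to one inequality.

\begin{theorem}\label{thm:network}
Let $Y$ be the multi-set of nodes of a connected network $(\gamma_j,Z^j)_j$, and let $N\ge1$ be an integer. Suppose that
\begin{equation}\label{eq:criterion}
3\sum_{y\in Y}f(y)\le N\int f\dd\mu\qquad\text{for every }f\in V\text{ with }f\ge0\text{ on }Y .
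\end{equation}
Then there are polynomials $p_j$, with all roots on $\TT$, such that $\bigsqcup_j\{\gamma_j(z):p_j(z)=0\}$ is a $V$-design of size $N$.

Suppose also that $V$ is given by a spanning set whose integrals, means over the circles and values at the nodes are rational. Then the $p_j$ can be taken rational, and computed in time polynomial in $N$ and the length of these data.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Let $\phi$ have degree at most $\tau$, and let $Z$ be a grid. On each arc of the grid, $|\phi|$ is at most its value at the initial point plus the integral of $|\phi'|$ over the arc. By Fact~\ref{fact:bern},
\[
\int_\TT|\phi|\le\frac1{100\pi\tau}\sum_{\zeta\in Z}|\phi(\zeta)|+\frac1{50}\int_\TT|\phi|,\qquad\text{so}\qquad 3\tau\int_\TT|\phi|\le\sum_{\zeta\in Z}|\phi(\zeta)| .
\]
Together with \eqref{eq:criterion}, this shows that
\[
\Lambda(f)=N\int f\dd\mu-2\sum_{y\in Y}f(y)-3\tau\sum_j\int_\TT f\circ\gamma_j
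\]
is non-negative whenever $f\ge0$ on $Y$. Fact~\ref{fact:farkas} gives weights $w_{j,\zeta}\ge2$ such that
\begin{equation}\label{eq:weights}
\sum_j\Bigl(\sum_{\zeta\in Z^j}w_{j,\zeta}f(\gamma_j(\zeta))+3\tau\int_\TT f\circ\gamma_j\Bigr)=N\int f\dd\mu\qquad(f\in V).
\end{equation}
Taking $f=1$ shows that the sum of all the weights is an integer.

Choose a rooted spanning tree of the network and visit its circles, children before parents. At a circle other than the root, let $\theta\in[0,1)$ be the fractional part of its current total weight. Choose a node that it shares with its parent. Subtract $\theta$ from the weight of this node on the child, and add $\theta$ to its weight on the parent. This preserves \eqref{eq:weights}.

Each weight is decreased at most once, so all weights remain at least $1$. At the end every circle other than the root has integer total weight, and hence so does the root. Apply Proposition~\ref{prop:circle} on each circle. The resulting multi-set satisfies $\sum_xf(x)=N\int f\dd\mu$ for all $f\in V$, and $f=1$ shows that it has $N$ points.

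For rational data, we have solved one linear program and then performed rational arithmetic on numbers of polynomial length.
\end{proof}

\section{Designs on compact homogeneous spaces}\label{sec:homog}

Let $G\subset SO(D)$ be a compact connected group. Suppose that its Lie algebra is spanned by matrices $A_1,\dots,A_q$ over $\QQ$ with $\exp(2\pi A_k)=I$. Put $c_k(e^{i\theta})=\exp(\theta A_k)$. The entries of $c_k(z)$ are rational Laurent polynomials in $z$. Let $b$ be the largest modulus of an eigenvalue of an $A_k$.

Let $x_0\in\QQ^D$, and suppose that $\cM=Gx_0$ has dimension $n\ge1$. Let $\mu$ be the invariant probability measure on $\cM$, and let $\cP_t$ be the space of real polynomials of degree at most $t$ restricted to $\cM$. With $V=\cP_t$ and $\tau=bt$, each map $z\mapsto c_k(z)x$ is a circle. We say that it has \emph{type} $k$. In this section, constants depend only on the $A_k$ and $x_0$.

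\begin{theorem}\label{thm:homog}
There is a constant $C_\cM$ such that, for all $t\ge1$ and $N\ge C_\cM t^n$, there is a $\cP_t$-design of size $N$ of the form
\[
\bigsqcup_j\{c_{k_j}(z)\,g_jx_0:p_j(z)=0\}.
\]
Each $g_j$ is a product of matrices $c_k(\zeta)$ with $\zeta\in\TT$ rational, and each $p_j$ is rational with all its roots on $\TT$. These data can be computed deterministically in time polynomial in $N$.
\end{theorem}

\subsection{Two lemmas}

Let $B(x,r)$ be the closed Euclidean ball intersected with $\cM$. Its measure does not depend on $x\in\cM$, and is at least a constant times $r^n$ for $r\le1$. There is also a constant $K$ such that any $x,y\in\cM$ satisfy
\begin{equation}\label{eq:exp}
y=\exp\Bigl(\sum_ks_kA_k\Bigr)x\qquad\text{for some }s_k\text{ with }\sum_k|s_k|\le K|x-y| .
\end{equation}
For $x=x_0$ and $y$ close to $x_0$, this is the implicit function theorem. For the remaining $y$, use that $\exp$ maps a bounded set onto $G$. Conjugation by $G$ gives the statement for all $x$.

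\begin{lemma}\label{lem:descent}
There is a rational $\alpha\in(0,1)$ such that, whenever $x,y\in\cM$ and $0<|x-y|\le\alpha$, some $k$ and $z\in\TT$ satisfy
\[
|A_kx|\ge\alpha\qquad\text{and}\qquad|c_k(z)x-y|\le(1-\alpha)|x-y| .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
Put $v=y-x$ and $r=|v|$. By \eqref{eq:exp}, $v=\sum_ks_kA_kx+O(r^2)$. Take the inner product with $v$. For small $r$, we find $k$ with $|\langle A_kx,v\rangle|\ge r/(2K)$, and in particular $|A_kx|\ge1/(2K)$. Now
\[
|\exp(\theta A_k)x-y|^2=r^2-2\theta\langle A_kx,v\rangle+O(\theta^2).
\]
Take $\theta$ of the appropriate sign, with $|\theta|$ a small constant multiple of $r$.
\end{proof}

\begin{lemma}\label{lem:osc}
For $f\in\cP_t$, put $\omega_r(x)=\max_{y\in B(x,r)}|f(y)-f(x)|$. Then
\[
\|\omega_r\|_{L^1(\mu)}\le(e^{Kq\tau r}-1)\,\|f\|_{L^1(\mu)} .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:osc}]
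Let $D_kf(x)$ be the derivative of $f(\exp(\theta A_k)x)$ at $\theta=0$. The operator $D_k$ preserves $\cP_t$. Applying Fact~\ref{fact:bern} on each circle of type $k$ and integrating gives $\|D_kf\|_1\le\tau\|f\|_1$. By \eqref{eq:exp} and Taylor's formula,
\[
\omega_r\le\sum_{j\ge1}\frac{(Kr)^j}{j!}\sum_{k_1,\dots,k_j}|D_{k_1}\cdots D_{k_j}f| .
\]
Integrate this inequality.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thm:homog}]
Fix an integer $K_0\ge b|x_0|$, which bounds the speed of every circle. Put
\[
m=\lambda t,\qquad\delta=K_0/m,\qquad r=3\delta/\alpha .
\]
Choose the integer constant $\lambda\ge100b$ so large that $r<\alpha$ and $e^{Kq\tau r}-1\le1/4$. Every circle is given the grid $Z_m$. Each of its points is then within $\delta$ of one of its nodes.

\emph{The network.} Start with a circle $z\mapsto c_k(z)x_0$ such that $|A_kx_0|\ge\alpha$; one exists by Lemma~\ref{lem:descent}. Repeat the following step as long as possible.
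\begin{quote}
Find a node $y$ and an index $k$ such that $|A_ky|\ge\alpha$ and $y$ is farther than $2\delta$ from all nodes of the existing circles of type $k$. Add the circle $z\mapsto c_k(z)y$.
\end{quote}
The network stays connected. The node $y$ is farther than $\delta$ from the earlier circles of type $k$, and the isometries $c_k(z)$ preserve those circles. So any two circles of the same type are more than $\delta$ apart. In particular the process stops. Let $Y$ be the final multi-set of nodes.

\emph{Each ball $B(x,\delta)$ contains $O(1)$ nodes.} By the separation, at most $3^D$ circles of each type meet the ball. Let $y$ be a point of the ball on one of these circles, say of type $k$. The speed is constant along the circle, so $|A_ky|\ge\alpha$. Hence $y$ has a component $y_l$, of norm bounded below by a positive constant, in an eigenspace of $A_k$ with eigenvalue $il\ne0$. We have
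\[
|\exp(\theta A_k)y-y|\ge|e^{il\theta}-1|\,|y_l| .
\]
So the parameters at which this circle lies in the ball are covered by at most $b$ arcs of length $O(1/m)$. These arcs contain $O(1)$ points of $Z_m$.

\emph{Every point of $\cM$ is within $r$ of a node.} Suppose that $y\in\cM$ has distance $\rho\in(0,\alpha]$ from $Y$, and let $x$ be a nearest node. Take $k$ and $z$ from Lemma~\ref{lem:descent}. Since the process has stopped, $x$ is within $2\delta$ of a circle of type $k$ in the network. Then so is $c_k(z)x$, which is therefore within $3\delta$ of a node. Thus $\rho\le(1-\alpha)\rho+3\delta$, that is, $\rho\le r$.

So the distance to $Y$ takes no value in $(r,\alpha]$. It is continuous on the connected space $\cM$ and vanishes somewhere, so it is at most $r$ everywhere.

\emph{The inequality \eqref{eq:criterion}.} Let $f\in\cP_t$ be non-negative on $Y$. Its negative part is at most $\omega_r$, and $\|\omega_r\|_1\le\frac14\|f\|_1$ by Lemma~\ref{lem:osc}. Hence $\|f\|_1\le\int f\dd\mu+\frac12\|f\|_1$, that is, $\|f\|_1\le2\int f\dd\mu$.

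For $y\in Y$ and $x\in B(y,\delta)$ we have $f(y)\le|f(x)|+\omega_r(x)$. Average over $x$, sum over $y$, and use the bound on the number of nodes in a ball:
\[
\sum_{y\in Y}f(y)\le O(\delta^{-n})\bigl(\|f\|_1+\|\omega_r\|_1\bigr)\le O(t^n)\int f\dd\mu .
\]
Thus Theorem~\ref{thm:network} applies for all $N\ge C_\cM t^n$.

\emph{Rationality.} There are $O(t^n)$ nodes. Each is obtained from $x_0$ by $O(t^n)$ multiplications by matrices $c_k(\zeta)$ with $\zeta\in Z_m$, so it is rational of polynomial length. The mean of a monomial over a circle is the constant term of a rational Laurent polynomial.

Finally, the polynomials of degree at most $t$ on $\RR^D$ form the direct sum of $\bigcap_k\ker D_k$ and $\sum_k\operatorname{im}D_k$. The integral over $\cM$ is evaluation at $x_0$ on the first summand and zero on the second. So the integrals of monomials are found by rational linear algebra.
\end{proof}

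\section{Constructions of unitary designs}\label{sec:unitary}

\subsection{Fixed dimension}

\begin{proof}[Proof of the Main Theorem, case \textup{(1)}]
Let $U\in U(d)$ act on complex $d^2\times d^2$ matrices by left multiplication with $U\otimes\overline U$, and let $x_0=I$. The orbit $\cM=\{U\otimes\overline U\}$ has dimension $d^2-1$. Every element of $\Hom(t,t)$ is a polynomial of degree $t$ on $\cM$.

The orthogonal projections $P$ onto the lines through $e_j$, $e_j+e_k$ and $e_j+ie_k$, for $j<k$, are rational and span the Hermitian matrices. So the subgroups $c_P(\TT)$ satisfy the hypotheses of Section~\ref{sec:homog}. Apply Theorem~\ref{thm:homog}, and lift each $g_j$ to the corresponding product $U_j$ of matrices $c_P(\zeta)$.
\end{proof}

\subsection{Arbitrary dimension}

In this subsection all constants are absolute, and $\tau=t$. Let $V$ be the space of real functions in $\Hom(t,t)$. Let $V_0$ be its subspace of mean zero, with the $L^2$ inner product. Both spaces are invariant under left and right translations. Define $\Phi(x)\in V_0$ by $\langle\Phi(x),f\rangle=f(x)$. Invariance gives $\|\Phi(x)\|^2=M-1$, so
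\[
\|f\|_\infty\le\sqrt M\,\|f\|\qquad(f\in V_0).
\]
Multiplication by $\overline{U_{11}}^{\,t}$ embeds $\Hom(t,0)$ in $\Hom(t,t)$. Hence
\begin{equation}\label{eq:M}
\binom{d^2+t-1}{t}\le M\le\binom{d^2+t-1}{t}^2 .
\end{equation}
In particular $d$, $t$ and the number of monomials spanning $\Hom(4t,4t)$ are bounded by a polynomial in $M$. Haar integrals of monomials are computed as in Section~\ref{sec:homog}.

We need three lemmas. The first two are proved in the Appendix. The third is the argument of Halmos and Kakutani \cite{HK} on products of symmetries.

\begin{lemma}\label{lem:start}
In deterministic time polynomial in $M$ one can compute a set $\Omega\subset U(d)$ with $|\Omega|\le M^4$, and a rational probability measure $\pi$ on $\Omega$ that agrees with Haar measure on $\Hom(2t,2t)$. Each element of $\Omega$ is given as $W\Delta W^{-1}$, with $W,\Delta$ rational unitary matrices and $\Delta$ diagonal.
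\end{lemma}

\begin{lemma}\label{lem:select}
Let $\xi_1,\dots,\xi_R$ be independent random real symmetric $m\times m$ matrices with given finite distributions and mean zero. Suppose that $\|\xi_j\|\le\varepsilon$, $\|\sum_j\EE\xi_j^2\|\le\varepsilon$ and $\varepsilon\log(2m)\le1/144$. Then an outcome with $\|\sum_j\xi_j\|\le1/4$ can be found in deterministic polynomial time.
\end{lemma}

\begin{lemma}\label{lem:chain}
For each $x\in\Omega$ there is a connected network $\Gamma_x$ with at most $\kappa=2005\,t$ nodes, among them $I$ and $x$. Its circles have the form $z\mapsto c_P(z)U$ with $P$ and $U$ rational.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Write $x=W\Delta W^{-1}$ and put $u_j=\Delta_{11}\cdots\Delta_{jj}$. For $j<d$, let $\Delta_j$ act as $\diag(u_j,\overline{u_j})$ on the coordinates $j,j+1$ and trivially on the others. Let $\Delta_d=\diag(1,\dots,1,u_d)$. Then $\Delta=\Delta_1\cdots\Delta_d$. Since
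\[
\begin{pmatrix}u&0\\0&\overline u\end{pmatrix}=\begin{pmatrix}0&u\\\overline u&0\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
the product of the $\Delta_j$ over odd $j<d$ is a product of two rational matrices $c_P(-1)$. The same holds for even $j<d$.

Conjugating by $W$, we get $x=c_{P_5}(z_5)\cdots c_{P_1}(z_1)$ with all $P_i$ and $z_i$ rational. Take the five circles $z\mapsto c_{P_i}(z)c_{P_{i-1}}(z_{i-1})\cdots c_{P_1}(z_1)$, with grids $Z_{100t}\cup\{z_i\}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem, case \textup{(2)}]
Put $R=\lceil C_0M\log M\rceil$. We apply Lemma~\ref{lem:select} three times, always with $\varepsilon=O(M/R)$ and $m\le M^4+M+R$. This is allowed if the constant $C_0$ is large enough. Note that $\EE_\pi\Phi=0$ and $\EE_\pi\Phi\Phi^{\mathsf T}=I$.

\emph{Step 1: points that can absorb errors.} Let $a_1,\dots,a_R$ be independent with law $\pi$. The block diagonal matrices
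\[
\xi_j=\frac1R\bigl(\Phi(a_j)\Phi(a_j)^{\mathsf T}-I\bigr)\ \oplus\ \frac1R\diag\bigl(\langle\Phi(a_j),\Phi(x)\rangle\bigr)_{x\in\Omega}
\]
have mean zero, and satisfy $\|\xi_j\|\le M/R$ and $\|\EE\xi_j^2\|\le M/R^2$. So we can fix the $a_j$ in such a way that
\[
J=\frac1R\sum_j\Phi(a_j)\Phi(a_j)^{\mathsf T}\qquad\text{and}\qquad e=\frac1R\sum_j\Phi(a_j)\in V_0
\]
satisfy $\|J-I\|\le1/4$ and $|e(x)|\le1/4$ for all $x\in\Omega$.

Put $f_i=J^{-1}\Phi(a_i)$, so that $\|f_i\|^2\le2M$ and $\|f_i\|_\infty\le2M$. Every $f\in V_0$ equals $\frac1R\sum_if(a_i)f_i$. Hence, for any finite measure $\nu$,
\begin{equation}\label{eq:absorb}
\nu-\frac1R\sum_i\nu(f_i)\,\delta_{a_i}\quad\text{vanishes on }V_0 .
\end{equation}

\emph{Step 2: a design with nearly equal weights.} Let $b_1,\dots,b_R$ be independent with law $(1-e)\pi$. This is a probability measure bounded by $\frac54\pi$, and $\EE\Phi(b_j)=-e$. So $\nu_1=\sum_j(\delta_{a_j}+\delta_{b_j})$ satisfies $\EE\nu_1(f)=0$ for $f\in V_0$. Apply Lemma~\ref{lem:select} to the matrices
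\[
\frac1R\Phi(b_j)\Phi(b_j)^{\mathsf T}\ \oplus\ \frac1R\diag\bigl(f_i(b_j)\bigr)_{i\le R}
\]
minus their means. Their norms are $O(M/R)$ and their second moments are $O(M/R^2)$. We obtain $b_j$ with $|\nu_1(f_i)|\le R/4$ for all $i$, and $\|\sum_j\Phi(b_j)\Phi(b_j)^{\mathsf T}\|\le3R/2$.

List the $a_j$ and $b_j$ as $x_1,\dots,x_{2R}$, with indices modulo $2R$. By \eqref{eq:absorb}, there are weights $w_j\in[\frac34,\frac54]$ such that
\begin{equation}\label{eq:balanced}
\sum_jw_jf(x_j)=0\qquad\text{and}\qquad\sum_jf(x_j)^2\le3R\|f\|^2\qquad(f\in V_0).
\end{equation}

\emph{Step 3: joining the points.} For $x,y\in\Omega$, let $\Gamma(x,y)$ be the union of the translated networks $x\Gamma_y$ and $\Gamma_xy$. They share the node $xy$, so $\Gamma(x,y)$ is connected. It has $x$ and $y$ among its nodes, and its circles are again of the form $c_P(z)U$ with rational data. Let $\beta_x$ and $\beta_{x,y}$ be the counting measures on the nodes of $\Gamma_x$ and $\Gamma(x,y)$. Then
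\[
\beta_{x,y}(f)=\int f(xu)\dd\beta_y(u)+\int f(uy)\dd\beta_x(u).
\]

Let $y$ have law $\pi$, and let $f\in V_0$. For fixed $u$ we have $\EE f(uy)=0$ and $\EE f(uy)^2=\|f\|^2$. Also \eqref{eq:balanced} applies to the function $x\mapsto f(xu)$. With the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:moments}
\sum_jw_j\,\EE\beta_{x_j,y}(f)=0,\qquad\sum_j\EE\beta_{x_j,y}(f)^2\le2\kappa\,(3R\kappa+2R\kappa)\|f\|^2 .
\end{equation}
Moreover $|\beta_{x,y}(f)|\le2\kappa\|f\|_\infty$.

Now let $y_1,\dots,y_{2R}$ be independent with law $\pi$, and put
\[
\eta_j=w_j\beta_{x_j,y_j}+w_{j+1}\beta_{x_{j+1},y_j},\qquad\nu_2=\sum_j\eta_j .
\]
Apply Lemma~\ref{lem:select} to the matrices $(\kappa R)^{-1}\diag(\eta_j(f_i))_{i\le R}$ minus their means. Their norms are $O(M/R)$. By \eqref{eq:moments}, the means sum to zero and the second moments sum to $O(M/R)$. We obtain $y_j$ with $|\nu_2(f_i)|\le\kappa R/4$ for all $i$.

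\emph{Conclusion.} The union of all $\Gamma(x_j,y_j)$ and $\Gamma(x_{j+1},y_j)$ is a connected network. Let $Y$ be its multi-set of nodes, and put
\[
\nu=\nu_2-\frac1R\sum_i\nu_2(f_i)\,\delta_{a_i}+\kappa\sum_jw_j\delta_{x_j}.
\]
By \eqref{eq:absorb} and \eqref{eq:balanced}, $\nu$ vanishes on $V_0$. So $\nu(f)=\nu(1)\int f\dd U$ for $f\in V$.

Since $\kappa w_j\ge3\kappa/4$, the last sum dominates the middle one. Thus $\nu$ is supported on $Y$, is at least $\frac34$ times the counting measure of $Y$, and has mass $O(\kappa R)$. If $f\in V$ is non-negative on $Y$, then
\[
0\le3\sum_{y\in Y}f(y)\le4\nu(f)=4\nu(1)\int f\dd U .
\]
So \eqref{eq:criterion} holds for every $N\ge4\nu(1)$, and $\nu(1)=O(tM\log M)$. Theorem~\ref{thm:network} completes the proof. Numerical approximation is used only to choose the network, whose circles are exactly rational.
\end{proof}

\subsection{Comparison with the lower bound}

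\begin{corollary}\label{cor:uniform}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $d$ and $t$, a unitary $t$-design on $U(d)$ of size at most
\[
C_\varepsilon M^{1+\varepsilon}\le C_\varepsilon\,l(d,t)^{2+2\varepsilon}
\]
can be constructed explicitly, in deterministic time polynomial in $M$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
By \eqref{eq:M}, $M\ge t^k/k!$ for every $k\le d^2-1$. Put $k_0=\lceil2/\varepsilon\rceil$. If $d^2-1\ge k_0$, then $t\log M=O_\varepsilon(M^\varepsilon)$, and we use case (2). For each of the finitely many other $d$ we have $t^{d^2-1}=O_d(M)$, and we use case (1). The last inequality is \eqref{eq:lower}.
\end{proof}

For fixed $t$, case (2) gives $O_t(d^{4t}\log d)$ points, whereas Kane's existence theorem gives $O_t(d^{8t})$.

\section{Designs on spheres and orthogonal groups}\label{sec:sphere}

The rotations in the coordinate planes satisfy the hypotheses of Section~\ref{sec:homog}. They act on unit vectors, on $SO(d)$ by multiplication, and on real projection matrices by conjugation. The subgroups $c_P(\TT)$ act in the same way on complex projection matrices. Theorem~\ref{thm:homog} therefore gives the following.

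\begin{corollary}
Let $\cM$ be a sphere, a special orthogonal group, or a real or complex Grassmannian, of dimension $n\ge1$. For every $t\ge1$ and every $N\ge C_\cM t^n$, there is an explicit $\cP_t$-design on $\cM$ of size $N$. Its coordinates are algebraic numbers, and it is computed in time polynomial in $N$.
\end{corollary}

The order $t^n$ is optimal. Indeed, if $f\in\cP_{\lfloor t/2\rfloor}$ vanishes on a design, then $\int f^2\dd\mu=0$. So the design has at least $\dim\cP_{\lfloor t/2\rfloor}\ge\binom{n+\lfloor t/2\rfloor}{n}$ points. A design on $SO(d)$, together with its translate by a reflection, is a design on $O(d)$. For spheres, the corollary is a constructive form of the theorem of \cite{BRV}, and its proof uses no degree theory or fixed point theorem.

\section{Discussion}\label{sec:discussion}

For fixed $d$, explicit designs now reach the optimal order of magnitude. The polynomials $p_j$ are given by a formula in the weights, but the weights come from a linear program. Our constants are large, and we claim no improvement in small cases such as the $4$-designs on $U(4)$ studied in \cite{BNOZ}. Irrational coordinates cannot be avoided in Theorem~\ref{thm:homog}: already on $S^1$, a $t$-design of rational points has size exponential in $t$ \cite{MSS}.

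We have not determined $l(d,t)$ when $d$ grows. Case (2) misses Kane's conjectured bound $O(M)$ by the factor $t\log M$. The factor $t$ is the number of points on a circle, and the logarithm comes from Lemma~\ref{lem:select}. For fixed $t\ge2$, the lower bound of \cite{RS} has order $d^{2t}$ while our upper bound has order $d^{4t}\log d$. The correct exponent remains open.

\appendix

\section{An algorithm for the initial weighted design}

We approximate Haar measure and then correct the weights. A reweighting of this kind is also used in \cite{DCM}.

\begin{proof}[Proof of Lemma~\ref{lem:start}]
We use Hurwitz's factorization of Haar measure. Let $g_k\in U(2)$ act on the coordinates $k,k+1$, with density $k|(g_k)_{12}|^{2k-2}$ relative to Haar measure on $U(2)$. If the $g_k$ are independent, then $g_1\cdots g_{d-1}e_d$ is uniform on the unit sphere, by induction on $d$. Multiplying on the right by an independent Haar element of $U(d-1)$ gives Haar measure on $U(d)$. So Haar measure is the law of a product of $\binom d2$ independent factors of this kind.

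Let $\eta=M^{-C_1}$, with $C_1$ a large integer constant. Using a fine net in $U(2)$, replace each factor by a rational distribution on $M^{O(1)}$ rational unitary matrices, within transport distance $\eta$ of it.

Multiply these factors one at a time. After each multiplication, use Fact~\ref{fact:farkas} to reduce the support to at most $\dim\Hom(4t,4t)\le M^4$ points, without changing the integrals on $\Hom(4t,4t)$. This space is translation invariant, so the integrals at each stage are those of the unreduced product. In particular all numbers have polynomial length.

Next replace each point of the support by a matrix $W\Delta W^{-1}$ within distance $\eta$, with $W$ and $\Delta$ as in the statement. This is numerical diagonalization to inverse polynomial accuracy. For example, one can apply Jacobi's method, with rational rotations, to a Cayley transform. Call the resulting measure $\pi_0$, and its support $\Omega$.

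On $\Hom(4t,4t)$ we have $\|f\|_\infty\le M^2\|f\|_2$. Differentiation along a skew-Hermitian matrix $A$ has norm at most $8t\|A\|$ on this space, with respect to $L^2$. So $f$ has Lipschitz constant $O(tM^2)\|f\|_2$, and $\pi_0$ integrates $f$ with error at most $\eta M^{O(1)}\|f\|_2$.

Let $\Psi$ be the analogue of $\Phi$ for $\Hom(2t,2t)$, so that $\|\Psi(x)\|\le M$. Put $v=\EE_{\pi_0}\Psi$ and $S=\EE_{\pi_0}\Psi\Psi^{\mathsf T}$. For large $C_1$ we have $\|v\|\le1/(4M)$ and $\|S-I\|\le1/2$. Then the function $g=S^{-1}v$ satisfies $\|g\|_\infty\le1/2$, and
\[
\EE_{\pi_0}(1-g)\Psi=v-Sg=0 .
\]
This is a rational linear system that determines $g$. Let $\pi$ be the normalization of the positive measure $(1-g)\pi_0$.
\end{proof}

\section{An algorithm for selecting points}

This is the method of pessimistic estimators for matrices \cite{WX}, in the form suggested by \cite{Tropp}.

\begin{proof}[Proof of Lemma~\ref{lem:select}]
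Replace $\xi_j$ by $\xi_j\oplus(-\xi_j)$, so that it suffices to bound the largest eigenvalue. Put $\theta=\sqrt{\log(2m)/\varepsilon}$. Since $\theta\varepsilon\le1$, we have
\[
\EE e^{\theta\xi_j}\preceq I+\theta^2\EE\xi_j^2\preceq\exp(\theta^2\EE\xi_j^2).
\]
For a fixed symmetric $H$ and a random symmetric $\xi$, Lieb's concavity theorem gives $\EE\Tr\exp(H+\xi)\le\Tr\exp(H+\log\EE e^\xi)$; see \cite[Corollary 3.3]{Tropp}. The logarithm is operator monotone and $\Tr\exp$ is monotone. It follows that
\[
T_i=\Tr\exp\Bigl(\theta\sum_{j\le i}\xi_j+\theta^2\sum_{j>i}\EE\xi_j^2\Bigr)
\]
has conditional expectation at most $T_{i-1}$, given $\xi_1,\dots,\xi_{i-1}$.

For $i=1,\dots,R$ in turn, choose an outcome of $\xi_i$ with $T_i\le2^{1/R}T_{i-1}$. The slack allows this to be done with polynomial precision. Then
\[
T_R\le2T_0\le2\cdot2m\,e^{\theta^2\varepsilon}\le(2m)^3,
\]
and hence $\|\sum_j\xi_j\|\le3\log(2m)/\theta=3\sqrt{\varepsilon\log(2m)}\le1/4$.
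\end{proof}

\end{document}
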